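\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\bla}{\boldsymbol\lambda}
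\allowdisplaybreaks

\title[Entropy correction for rogue waves]{An entropy correction to the large deviation formula for rogue waves in the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The large deviation theory of rogue waves of Dematteis, Grafke and Vanden-Eijnden predicts that a wave of large height $z$ has probability $\exp(-(1+o(1))I(z))$, where $I(z)$ is the least Gaussian action of an initial datum producing it. We disprove this prediction for the focusing cubic Schr\"odinger equation on the circle, at every positive time and for every sufficiently smooth power-law spectrum. The true exponent contains an entropy term of the same order as the action. We bound the exponent from both sides by means of one explicit functional, and the two bounds merge for weak seas and for narrow-banded seas. For weak seas the correction is asymptotically $\pi z$. For strong seas it exceeds the action by an arbitrarily large factor. The proofs combine Darboux transformations, potential theory and a quasi-invariance estimate for Gaussian measures.

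\medskip
\noindent\textit{Keywords}: Nonlinear Schr\"odinger equation, rogue waves, large deviations, instanton, Darboux transformation

\noindent\textit{Mathematics Subject Classification}: 35Q55, 60F10, 37K35, 60G15
\end{abstract}

\maketitle

\section{Introduction}

The focusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
iu_t+u_{xx}+2|u|^2u=0,\qquad x\in\mathbb T=\R/2\pi\Z,
\end{equation}
governs the envelope of a wave train in deep water or in an optical fibre. It is the basic model for rogue waves, that is, rare waves much higher than their surroundings.

For NLS driven by a small noise, large deviation principles (LDP) were proved by Gautier \cite{Gau} in the Gaussian case and by Zhu, Liu and Zhai \cite{ZLZ} in the L\'evy case. One of the motivations given in \cite{ZLZ} is to find out how likely rogue waves are. A Freidlin--Wentzell principle does not settle this question, because it fixes the event and lets the noise vanish. In the rogue wave problem the statistics of the sea are given, and the large parameter is the height of the wave.

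Dematteis, Grafke and Vanden-Eijnden \cite{DGV} proposed that the same variational formula holds in this limit; see also \cite{DGOV}. Let the initial datum be Gaussian, let $P_T(z)$ be the probability that $\max_x|u(T,x)|\ge z$, and let $I_T(z)$ be the least Gaussian action of a datum with this property. The minimizers are called instantons. The prediction is
\begin{equation}\label{conj}
\lim_{z\to\infty}\frac{-\log P_T(z)}{I_T(z)}=1 .
\end{equation}
Garrido, Grande, Kurianski and Staffilani \cite{GGKS} proved a weakly nonlinear version, with a Gaussian rate, and posed the fully nonlinear case as an open problem. Their theorem was extended to slowly decaying spectra in \cite{FY,LW}. There are related results for a resonant NLS \cite{Gra}, water waves \cite{BGMS}, KdV \cite{BG} and quasi-periodic data \cite{XL}. These works concern weak nonlinearities or small amplitudes.

The purpose of this paper is to show that \eqref{conj} fails for \eqref{NLS} and to identify the missing term. Write $\|\phi\|_c^2$ for the Gaussian action. For power-law spectra, $I_T(z)/z$ tends to the minimum of $\|\phi\|_c^2$ under the constraint $\int|\phi|^2\ge2$. We prove that $-z^{-1}\log P_T(z)$ is governed instead by
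\[
\cJ(\phi)=\|\phi\|_c^2+\|\phi\|_{L^\infty}^{-2}.
\]
Under the same constraint, it lies asymptotically between the minimum of $\cJ$ over all $\phi$ and, if the spectrum decays fast enough, the minimum over plane waves. The first term of $\cJ$ is the cost of a large initial datum $\sqrt z\,\phi$. The second is the cost of synchronizing its nonlinear modes. There are of order $\sqrt z$ such modes, and each has to be tuned with precision $e^{-c\sqrt z}$. The action does not see this cost. The second term has the form of the Rayleigh law found numerically for the unstable plane wave in \cite{AZ}. For strong narrow-banded seas our rate is consistent with the Bessel-type tail found numerically in \cite{ARS}.

The first difficulty is to bound $P_T(z)$ from above with no information on the law of $u(T)$. We use Darboux transformations, which commute with the flow. A potential-theoretic argument shows that, at a high peak, the two Floquet solutions of the Zakharov--Shabat system are exponentially close to parallel. The Darboux transformation producing such a peak is then exponentially sensitive to its spectral parameter, and an area estimate shows that few parameters can be so sensitive. On the other hand, a small change of these parameters hardly changes the law of the initial datum. A chain of order $\sqrt z$ transformations gives the entropy term.

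The second difficulty is a lower bound with the same constant. A plane wave of amplitude $A$ has about $2A$ unstable modes, with growth rates of order $A^2$, so a perturbation of it goes through very many nonlinear oscillations before time $T$. We follow instead an auxiliary orbit, which is kept near the plane wave by Darboux involutions. A balancing argument decides when to apply them.

Several ingredients come from earlier work. The amplitude bound in Lemma \ref{lem-V} is a relative of the finite-gap bounds of Wright \cite{Wri} and Bertola and Tovbis \cite{BT}. Darboux transformations of unstable periodic waves are studied in \cite{LM}. The recurrence of a fixed number of unstable modes, with their mutual shifts, was computed by Grinevich and Santini \cite{GS}. Synchronization by a fixed point argument followed by a Lipschitz estimate appears in \cite{BGMS}. We also use Ramer's change of variables \cite{Ram} and Spencer's hyperbolic cosine potential \cite{Spe}.

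The paper is organized as follows. Section \ref{sec-main} states the main result. Section \ref{sec-spec} treats the spectral problem. Section \ref{sec-proof} derives the theorem from two propositions, which are proved in Sections \ref{sec-up} and \ref{sec-low}.

\section{Assumptions and statement of the main result}\label{sec-main}

We write $\phi=\sum_k\hat\phi_ke^{ikx}$ and $M(\phi)=\int_{\mathbb T}|\phi|^2dx$. The upper half-plane is $\HH$. For $r\ge1$ the norm of $H^r=H^r(\mathbb T)$ is normalized so that it dominates $\|\cdot\|_\infty$. Equation \eqref{NLS} defines a global continuous flow $\Phi_t$ on $H^r$. It conserves $M$ and the energy $\int(|u_x|^2-|u|^4)dx$.

\begin{assumption}\label{ass}
The initial datum is $u_0=\sum_{k\in\Z}c_k\mathfrak g_ke^{ikx}$, where the $\mathfrak g_k$ are independent with density $\pi^{-1}e^{-|\zeta|^2}$ on $\CC$. For some $s\ge4$ and $C\ge1$,
\[
C^{-1}(1+|k|)^{-s}\le c_k\le C(1+|k|)^{-s},\qquad k\in\Z .
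\]
\end{assumption}

We regard $\PP$ as the law of $u_0$ on $H^{s-1}$ and put $u(t)=\Phi_tu_0$. Let $c_*=\max_kc_k$ and $\|\phi\|_c^2=\sum_k|\hat\phi_k|^2/c_k^2$. Define
\[
P_T(z)=\PP\big(\|u(T)\|_\infty\ge z\big),\qquad
I_T(z)=\inf\big\{\|\phi\|_c^2:\ \|\Phi_T\phi\|_\infty\ge z\big\}.
\]
The three rates in our result are $R_0=1/(\pi c_*^2)$,
\[
R_-=\inf\big\{\cJ(\phi):M(\phi)\ge2\big\},\qquad \cJ(\phi)=\|\phi\|_c^2+\|\phi\|_\infty^{-2},
\]
and the same infimum taken over plane waves,
\begin{equation}\label{Rplus}
R_+=\min_{r\ge1/\pi}\Big(\frac r{c_*^2}+\frac1r\Big)=
\begin{cases}R_0+\pi,&c_*\le1/\pi,\\ 2/c_*,&c_*\ge1/\pi.\end{cases}
\end{equation}

\begin{theorem}\label{thm}
Let Assumption \ref{ass} hold and let $T>0$.
\begin{itemize}
\item[(a)] We have
\[
\liminf_{z\to\infty}-\frac1z\log\PP\Big(\sup_{|t|\le T}\|u(t)\|_\infty\ge z\Big)\ge R_- .
\]
\item[(b)] There is an absolute constant $s_0$ such that, if $s\ge s_0$,
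\[
\limsup_{z\to\infty}-\frac1z\log P_T(z)\le R_+ .
\]
\item[(c)] The instanton action satisfies $I_T(z)/z\to R_0$ as $z\to\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let Assumption \ref{ass} hold, let $T>0$ and put $\varsigma^2=\sum_kc_k^2$.
\begin{itemize}
\item[(1)] The prediction \eqref{conj} is false:
\[
\liminf_{z\to\infty}\frac{-\log P_T(z)}{I_T(z)}\ge\frac1{R_0}\min_{r\ge R_0}\Big(r+\frac1{\varsigma^2r}\Big)>1 .
\]
The middle expression is at least $2\pi c_*^2/\varsigma$, which tends to infinity when the spectrum is multiplied by a large constant.
\item[(2)] Suppose that $c_*$ is attained at a single index $k_*$, and put $d=\sum_{k\ne k_*}(c_k^{-2}-c_*^{-2})^{-1}$. Then $R_+-\pi^3d\le R_-\le R_+$. If moreover $s\ge s_0$ and $c_*\le1/\pi$, then every limit point of
\[
\frac{-\log P_T(z)-I_T(z)}{z},\qquad z\to\infty,
\]
lies in $[\pi-\pi^3d,\pi]$.
\end{itemize}
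\end{corollary}

\begin{proof}
For (1), note that $\|\phi\|_\infty\le\varsigma\|\phi\|_c$ and that $M(\phi)\ge2$ implies $\|\phi\|_c^2\ge R_0$. For (2), let $r=M(\phi)/2\pi\ge1/\pi$. Then $\|\phi\|_\infty\le\sqrt r+\sum_{k\ne k_*}|\hat\phi_k|$. The convexity of $y\mapsto y^{-2}$ gives
\[
\cJ(\phi)\ge\frac r{c_*^2}+\frac1r+\sum_{k\ne k_*}\Big((c_k^{-2}-c_*^{-2})|\hat\phi_k|^2-2\pi^{3/2}|\hat\phi_k|\Big)\ge R_+-\pi^3d.\qedhere
\]
\end{proof}

\begin{remark}
If $c_k$ is replaced by $\eps c_k$, then $d=O(\eps^2)$. Thus for weak seas the correction to the instanton rate is $\pi+O(\eps^2)$, whatever the time and the shape of the spectrum. The number $d$ is also small for a narrow spectrum of any strength, and then the rate is close to \eqref{Rplus}.
\end{remark}

\begin{remark}
We do not prove that $z^{-1}\log P_T(z)$ converges. Also, our proof uses infinitely many random modes with a power-law spectrum. It says nothing about the truncated Gaussian spectra and the modified equation used in the computations of \cite{DGV}.
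\end{remark}

\section{The spectral problem}\label{sec-spec}

We recall some classical facts; see \cite{FT,MS}. Let $\sigma_1,\sigma_3$ be the Pauli matrices. Equation \eqref{NLS} is the compatibility condition of
\begin{align}
\psi_x&=(-i\lambda\sigma_3+U)\psi,\qquad U=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\label{Lx}\\
\psi_t&=\big(-2i\lambda^2\sigma_3+2\lambda U+i\sigma_3(U_x-U^2)\big)\psi.\label{Lt}
\end{align}
The first equation reads $\cL_u\psi=\lambda\psi$ with $\cL_u=i\sigma_3(\partial_x-U)$. Replacing $u$ by $e^{i\vartheta}u$ replaces $\psi$ by $e^{i\vartheta\sigma_3/2}\psi$.

Let $\cM_u(\lambda)$ be the transfer matrix of \eqref{Lx} from $0$ to $2\pi$. It is entire, has determinant one, lies in $SU(2)$ for real $\lambda$, and satisfies $\|\cM_u(\lambda)\|\le e^{2\pi|\Im\lambda|}$. Potentials with the same function $\Delta=\frac12\operatorname{tr}\cM_u$ are called \emph{isospectral}. Translations and $\Phi_t$ preserve $\Delta$. The mass and energy of a smooth potential are determined by $\Delta$. The zeros of $\Delta\mp1$ are the periodic and antiperiodic eigenvalues of $\cL_u$, counted with algebraic multiplicity.

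A \emph{Floquet solution} is a solution $\psi\ne0$ of \eqref{Lx} with $\psi(x+2\pi)=\rho\psi(x)$ for some multiplier $\rho$. Given one at $\lambda\in\HH$, let $P(x)$ be the orthogonal projection onto $\psi(x)$ and set
\begin{equation}\label{Darboux}
\tilde u=u+4\Im\lambda\;P_{12},\qquad D(\mu)=(\mu-\lambda)P+(\mu-\bar\lambda)(I-P).
\end{equation}
Note that $|\tilde u-u|\le2\Im\lambda$. This \emph{Darboux transformation} has the following properties.
\begin{itemize}
\item[(D1)] The matrix $D(\mu)$ maps solutions of \eqref{Lx} for $(u,\mu)$ to solutions for $(\tilde u,\mu)$. Since $P$ is periodic, $\tilde u$ is periodic and isospectral to $u$.
\item[(D2)] The function $\tilde\psi=(-\bar\psi_2,\bar\psi_1)/|\psi|^2$ is a Floquet solution for $(\tilde u,\lambda)$ with multiplier $1/\rho$. The transformation built from it takes $\tilde u$ back to $u$.
\item[(D3)] Suppose that the Floquet solutions used are determined, up to scalars, by their spectral parameters and multipliers. Then the transformations commute with $\Phi_t$, and transformations at different spectral parameters commute with each other.
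\end{itemize}

The next lemma relates the amplitude of a potential to its transfer matrix.

\begin{lemma}\label{lem-V}
Let $u_0,u\in H^2$ be isospectral, $B=1+\|u_0\|_{H^2}$ and $M=M(u_0)$. There is a superharmonic function $V\ge0$ on $\HH$ such that, with an absolute constant $C$,
\begin{gather}
\limsup_{y\to\infty}yV(iy)\le\tfrac12M-|u(0)|+CB^{3/2},\label{V1}\\
V(\lambda)\ge2\pi\Im\lambda-\log\|\cM_u(\lambda)-\rho I\|-C\qquad(\Im\lambda\ge1,\ \rho\in\CC).\label{V2}
\end{gather}
In particular,
\begin{equation}\label{amp}
\sup_{t\in\R}\|\Phi_tu_0\|_\infty\le\tfrac12M(u_0)+C(1+\|u_0\|_{H^2})^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
For the potential $u_0$ let $\mathcal G=I-\frac i{2\lambda}\sigma_3U+\frac1{4\lambda^2}U_x$, and let $|\lambda|\ge R:=CB^{3/2}$. The substitution $\psi=\mathcal G\phi$ turns the coefficient matrix of \eqref{Lx} into $-i(\lambda+|u_0|^2/2\lambda)\sigma_3$, plus a term with $L^1$ norm $O(B^3|\lambda|^{-2})$. Put $\varphi=2\pi\lambda+M/2\lambda$. By Gronwall's lemma,
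\begin{equation}\label{asy}
\cM_{u_0}=\mathcal G(0)\Big(e^{-i\varphi\sigma_3}+O\big(B^3|\lambda|^{-2}e^{|\Im\varphi|}\big)\Big)\mathcal G(0)^{-1}.
\end{equation}
Since $1-\Delta^2=\det(\cM_{u_0}-\Delta I)$, we have $2\sqrt{1-\Delta^2}\le e^{h}$ on $\R$, where
\[
h(\xi)=\log2\quad(|\xi|\le R),\qquad h(\xi)=\log\big(2|\sin\varphi(\xi)|+CB^3\xi^{-2}\big)\quad(|\xi|>R).
\]
Let $\mathcal P$ be the Poisson integral of $h$. For $|\xi|>R$ we have $\pi\le\varphi'\le2\pi$. Hence the negative part of $h$ has bounded integral over unit intervals, and $\mathcal P\ge-C$ for $\Im\lambda\ge1$. For $|\xi|>R$ we also have
\[
h\le\log|2\sin\varphi|+C\big(B^3\xi^{-2}/|\sin\varphi|\big)^{2/3}.
\]
The function $\log|2\sin\varphi|$ has a bounded primitive in $\varphi$, and the weight $y^2(\xi^2+y^2)^{-1}/\varphi'(\xi)$ decreases with $|\xi|$. Therefore
\[
y\mathcal P(iy)=\frac1\pi\int\frac{y^2h(\xi)}{\xi^2+y^2}d\xi\le CR+C+CB^2R^{-1/3}\le CB^{3/2}.
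\]

After a phase rotation we may assume that $u(0)\ge0$. The function
\[
F(\lambda)=e^{2\pi i\lambda}(1,-1)\cM_u(\lambda)(1,1)^{\top}
\]
is bounded and holomorphic in $\HH$. For real $\lambda$ let $(\alpha,\beta)$ be the first row of $\cM_u$. Then $|F|=2|i\Im\alpha+\Re\beta|\le2\sqrt{1-\Delta^2}$. So $V=\mathcal P-\log|F|$ is nonnegative and superharmonic. Subtracting $\rho I$ from $\cM_u$ does not change $F$, which gives \eqref{V2}.

Now apply \eqref{asy} to $u$ at $\lambda=iy$, $y\to\infty$. Taking traces shows that $M(u)=M$, and then
\[
F(iy)=1+\big(u(0)-M/2\big)/y+O(y^{-2}).
\]
This proves \eqref{V1}. Since $V\ge0$, \eqref{amp} follows.
\end{proof}

\section{Proof of the main result: Theorem \ref{thm}}\label{sec-proof}

The theorem follows from two propositions. The first says that smooth data of amplitude $aA$ reach the height $A^2$ with relative probability at most about $e^{-A^2/a^2}$.

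\begin{proposition}\label{prop-up}
Let Assumption \ref{ass} hold and let $L\ge1$. There is $C_L$ such that the following holds for $0<\delta<1/10$, $1/2\le a\le L+1$ and all large $A$. Let $\cC$ be a Borel subset of
\[
\cK=\{u_0:\ \|u_0\|_{H^{s-1}}\le LA,\ \|u_0\|_\infty\le aA\},
\]
and let $\cC'$ be its open $1$-neighbourhood in $H^{s-1}$. Then for every $t\in\R$,
\[
\PP\big(u_0\in\cC,\ |u(t,0)|\ge A^2-1\big)\le\PP(\cC')\,e^{-(a^{-2}-C_L\delta)A^2}+e^{-A^3/2}.
\]
\end{proposition}

The second proposition is a converse near plane waves. Put $n=\lfloor2A\rfloor$, and call $A$ \emph{admissible} if $2A-n\in[\frac14,\frac34]$. We split a function $q$ of mean zero as $q=p+w$, where $p\in\CC^{2n}$ has frequencies $1\le|k|\le n$ and $w$ has frequencies $|k|>n$. Set
\[
v_q=\Big(A^2-\sum_k|\hat q_k|^2\Big)^{1/2}+q,\qquad\text{so that } M(v_q)=2\pi A^2 .
\]

\begin{proposition}\label{prop-low}
There is an absolute constant $C_0$ with the following property. Let $T>0$, $0<\varrho\le1$ and $\delta>0$, and let $A$ be admissible and large enough. Let $w\in H^3$ have frequencies $|k|>n$ and satisfy $\|w\|_{H^1}\le A^{-C_0}$. Then the set of $p\in\CC^{2n}$ such that
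\[
\|p\|_{H^1}\le A^{C_0}\big(e^{-\sqrt A}+\|w\|_{H^1}^2\big),\qquad|(\Phi_Tv_{p+w})(0)|\ge(\pi\varrho-\delta)A^2
\]
has Lebesgue measure at least $\exp(-(\pi^2\varrho^2+\delta)A^2)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
(a) Let $A=\sqrt z$. By Schilder's theorem for Gaussian measures \cite{DS}, $u_0/A$ satisfies the LDP in $H^{s-1}$ with speed $A^2$ and rate $\|\cdot\|_c^2$. Fix $L$ so large that $\PP(\|u_0\|_{H^{s-1}}>LA)\le e^{-R_-A^2}$ for large $A$.

Suppose that $\|u_0\|_{H^{s-1}}\le LA$ and that $|u|$ reaches $A^2$ for some $|t|\le T$. By \eqref{amp}, $M(u_0)\ge(2-\delta)A^2$, and so $\|u_0\|_\infty>A/2$. Thus $u_0$ belongs to one of finitely many sets
\[
\cC_a=\{u_0\in\cK:\ M(u_0)\ge(2-\delta)A^2,\ \|u_0\|_\infty\ge(a-\delta)A\},
\]
where $a=\frac12+\delta,\frac12+2\delta,\dots$ and $a\le L+1$. The conservation laws and \eqref{NLS} bound $\|u(t)\|_{H^1}$ and $\|u_t\|_{H^{-1}}$ by a power of $A$. Hence $u$ is H\"older continuous in $(t,x)$ with constant $A^C$, and $|u|\ge A^2-1$ at some point of a fixed net of $A^C$ points. The measure $\PP$ and the sets $\cC_a$ are translation invariant, so Proposition \ref{prop-up} applies at each point of the net.

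For large $A$ the set $A^{-1}\cC_a'$ lies in the closed set where $M(\phi)\ge2-2\delta$ and $\|\phi\|_\infty\ge a-2\delta$. There
\[
\|\phi\|_c^2+a^{-2}\ge\cJ(\phi)-C\delta\ge(1-\delta)\cJ\big(\phi/\sqrt{1-\delta}\big)-C\delta\ge(1-\delta)R_--C\delta .
\]
The LDP upper bound for $\PP(\cC_a')$ now gives (a) on letting $\delta\to0$.

(b) By Galilean invariance we may assume that $c_0=c_*$. Let $s_0=C_0+4$. Fix $\varrho\in(0,1]$ and $\delta<\pi\varrho$, and put $A_0^2=z/(\pi\varrho-\delta)$. Choose an interval of admissible numbers of length $1/4$ in $[A_0,A_0+1]$.

Up to a constant phase, $u_0=v_q$, where $2\pi A^2=M(u_0)$ and $q$ has the law of $u_0-\hat u_0(0)$. Given $q$, the density of $A^2$ is at least $c_*^{-2}e^{-A^2/c_*^2}$ for $A^2>\sum|\hat q_k|^2$. With probability at least $1/2$ we have $\|w\|_{H^1}^2\le CA_0^{3-2s}$. For such $w$, and for $A$ in the chosen interval, Proposition \ref{prop-low} applies. The vectors $p$ that it provides satisfy $\|p\|_c\le CA^s\|p\|_{H^1}\le1$, so their Gaussian density is at least $e^{-1}(\pi c_*^2)^{-2n}$. By Fubini's theorem,
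\[
\limsup_{z\to\infty}-\frac1z\log P_T(z)\le\frac{c_*^{-2}+\pi^2\varrho^2+\delta}{\pi\varrho-\delta}.
\]
Let $\delta\to0$ and put $r=1/(\pi\varrho)$ to obtain \eqref{Rplus}.

(c) By \eqref{amp}, $\|\Phi_T\phi\|_\infty\le\pi c_*^2\|\phi\|_c^2+C(1+\|\phi\|_c)^{3/2}$. Hence $\liminf I_T(z)/z\ge R_0$. Conversely, assume again that $c_0=c_*$, and use Proposition \ref{prop-low} with $w=0$ and $\varrho=1$. It gives a datum of action $A^2/c_*^2+o(1)$ that reaches the height $(\pi-\delta)A^2$ at time $T$.
\end{proof}

\section{Proof of Proposition \ref{prop-up}}\label{sec-up}

In this section $C$ may depend on $L$, $\delta$ and the sequence $(c_k)$, while $C_L$ depends only on $L$. Let $\cK_r$ be the open $r$-neighbourhood of $\cK$ in $H^{s-1}$. Put
\[
\Sigma=[0,iaA],\qquad\Gamma=\{\lambda:\ \dist(\lambda,\Sigma)=\delta^2A,\ \Im\lambda\ge\delta A\}.
\]
Let $\Omega_r$ be the open $r$-neighbourhood of $\Gamma$, and write $\Omega=\Omega_1$. For $b\ge0$ set
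\[
h_b(\lambda)=\Im\big(\lambda-\sqrt{\lambda^2+b^2}\big),\qquad\lambda\in\HH\setminus[0,ib],
\]
where the root lies in $\HH$. This function is harmonic, $0\le h_b\le\min(b,\Im\lambda)$, and $yh_b(iy)\to b^2/2$ as $y\to\infty$.

\begin{lemma}\label{lem-WKB}
Let $u\in\cK_3$ and $\lambda\in\Omega_4$. Then $\cM_u(\lambda)$ has eigenvalues $\rho^{\pm1}$ with
\begin{equation}\label{rho}
\log|\rho|=2\pi\Im\lambda-\int_{\mathbb T}h_{|u(x)|}(\lambda)\,dx+O(1)\ge A/C .
\end{equation}
The corresponding Floquet solutions $\psi_+$ and $\psi_-$ are parallel to $(1,m_+)$ and $(m_-,1)$. We have $|m_\pm|\le C$, and $|1-m_+(\lambda)m_-(\lambda')|\ge1/C$ for $\lambda,\lambda'\in\Omega_4$ with $|\lambda-\lambda'|\le1$. The maps $u\mapsto m_\pm$ from $\cK_3$ to $H^s$ have $C^1$ norm at most $A^C$.
\end{lemma}

\begin{proof}
Let $\nu=-i\sqrt{\lambda^2+|u|^2}$. By scaling and compactness, $\Re\nu\ge A/C$. The slope $m=\psi_2/\psi_1$ solves $m_x=2i\lambda m-\bar u-um^2$. The right side vanishes at $m_0=-\bar u/(\nu-i\lambda)$, and $\|m_0\|_{C^1}\le C$. The difference $f=m-m_0$ solves
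\[
f_x+2\nu f=-uf^2-\partial_xm_0 .
\]
The operator $\partial_x+2\nu$ has an inverse of norm $O(1/A)$ on $C(\mathbb T)$. The contraction principle gives a periodic solution $f=O(1/A)$, which defines $m_+$. Its multiplier satisfies $\log\rho=\int(\nu+uf)dx$, and \eqref{rho} follows.

In the same way $m_-=-u/(\nu-i\lambda)+O(1/A)$. Hence
\[
1-m_+(\lambda)m_-(\lambda')=2\nu/(\nu-i\lambda)+O(1/A),
\]
which is bounded away from zero.

The Riccati equation gains one derivative. Using it finitely many times, together with the algebra property of Sobolev spaces, gives $\|m_\pm\|_{H^s}\le A^C$. The linearized operator $\partial_x+2\nu+2uf$ also has an inverse of norm $O(1/A)$ on $C(\mathbb T)$. By the same bootstrap this inverse has norm at most $A^C$ from $H^{s-1}$ to $H^s$. The implicit function theorem gives the last assertion.
\end{proof}

Call $u\in H^{s-1}$ \emph{allowed} if it is isospectral to an element of $\cK_3$. For such $u$ and $\lambda\in\Omega_4$, the multipliers $\rho^{\pm1}$ are distinct. Let $B^\pm_\lambda u$ be the Darboux transform built from $\psi_\pm$. By (D1)--(D3), these maps preserve the allowed potentials and commute with each other and with $\Phi_t$. Moreover $B_\lambda^-=(B^+_\lambda)^{-1}$. Define
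\[
K(u,\lambda)=\frac{|\psi_+(0)|\,|\psi_-(0)|}{|\det(\psi_+(0),\psi_-(0))|}\ge1 .
\]
This is the norm of either spectral projection of $\cM_u(\lambda)$. The next lemma shows that a high peak makes $K$ exponentially large.

\begin{lemma}\label{lem-large}
There is $C_L$ with the following property. Let $u\in H^{s-1}$ be isospectral to some $u_0\in\cK$. Suppose that $0<h\le A^2$ and $|u(0)|\ge h+C_L\delta A^2$. Then the set
\[
\Big\{\lambda\in\Omega:\ \log K(u,\lambda)>\frac{2h}{(aA)^2}\Im\lambda\Big\}
\]
has area at least $A^{-2}$.
\end{lemma}

\begin{proof}
Suppose that the area is smaller. Put $\kappa=2h/(aA)^2\le8$ and $V_0=\int h_{|u_0(x)|}dx$. The function $V_0$ is bounded and harmonic in $\HH\setminus\Sigma$, and $yV_0(iy)\to M(u_0)/2$.

Let $V$ be given by Lemma \ref{lem-V}. Since $\|\cM_u-\rho^{-1}I\|\le2|\rho|K$, \eqref{V2} and \eqref{rho} give $V\ge V_0-\log K-C$ on $\Omega$. Average this over the unit disc about a point of $\Gamma$, and use $V\ge0$ on the exceptional set. The function $V$ is superharmonic, while $V_0-\kappa\Im\lambda$ is harmonic and $O(A)$ on the disc. Therefore
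\[
V\ge V_0-\kappa\Im\lambda-C\qquad\text{on }\Gamma .
\]
On $\Gamma$ the number $\lambda^2+a^2A^2$ is within $C_L\delta^2A^2$ of $[0,\infty)$. So its square root has imaginary part at most $C_L\delta A$, that is, $\Im\lambda\le h_{aA}+C_L\delta A$. Where $\Im\lambda\le\delta A$ we have $V_0\le2\pi\delta A$, and $V_0$ vanishes on $\R$. Consequently, for a suitable $C_L'$, the superharmonic function
\[
V-V_0+\kappa h_{aA}+C_L'\delta A^2\,\Im\frac{-1}{\lambda+iA}
\]
has nonnegative lower limit at every finite boundary point of the domain $\{\lambda\in\HH:\dist(\lambda,\Sigma)>\delta^2A\}$. It is bounded below, so it is nonnegative in this domain.

Put $\lambda=iy$, multiply by $y$ and use \eqref{V1}. The mass cancels, and we get
\[
|u(0)|\le\tfrac12\kappa a^2A^2+C_L'\delta A^2+CA^{3/2}=h+C_L'\delta A^2+CA^{3/2}.
\]
This contradicts the hypothesis with $C_L=C_L'+1$.
\end{proof}

On the other hand, $K$ is rarely large along a family of Darboux transforms.

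\begin{lemma}\label{lem-area}
For every allowed $v$, we have $\int_\Omega K(B^-_\lambda v,\lambda)^2\,d^2\lambda\le A^C$.
\end{lemma}

\begin{proof}
For a holomorphic $\CC^2$-valued function $\psi$ put $\psi^\#=|\det(\psi,\psi')|/|\psi|^2$. This depends only on the line spanned by $\psi$. Away from the zeros of $\psi$, the Laplacian of $\log|\psi|$ is $2(\psi^\#)^2$. Let $S(\mu)$ be this quantity for the line of $\psi_-(0)$, taken for the potential $v$ at the parameter $\mu$.

Fix $\lambda$ and let $u=B_\lambda^-v$, so that $v=B^+_\lambda u$. Choose an orthonormal basis whose first vector is parallel to $\psi_+(0)$ for $(u,\lambda)$. Let $(\alpha(\mu),1)$ represent $\psi_-(0)$ for $(u,\mu)$, with $\mu$ near $\lambda$. Then $K(u,\lambda)^2=1+|\alpha(\lambda)|^2$. By (D1), the corresponding vector for $v$ is $\big(\frac{\mu-\lambda}{\mu-\bar\lambda}\alpha(\mu),1\big)$. Differentiating at $\mu=\lambda$ gives the identity
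\begin{equation}\label{key}
K(B_\lambda^-v,\lambda)^2=1+4(\Im\lambda)^2S(\lambda)^2 .
\end{equation}

Now let $\lambda_0\in\Omega$, and let $f$ be a unit eigenvector of $\cM_v(\lambda_0)$ for $\rho^{-1}$. The holomorphic vector $\psi(\mu)=(\cM_v(\mu)-\rho(\mu)I)f$ lies in the line of $\psi_-(0)$. It satisfies $|\psi(\lambda_0)|\ge1$, and $|\psi|\le e^{CA}$ for $|\mu-\lambda_0|\le2$. Jensen's formula for the subharmonic function $\log|\psi|$ gives $\int_{|\mu-\lambda_0|\le1}S^2\le CA$. Cover $\Omega$ by $O(A)$ unit discs and use \eqref{key}.
\end{proof}

We also need a quantitative form of the change of variables in \cite{Ram}.

\begin{lemma}\label{lem-Gauss}
Let $F:H^{s-1}\to H^s$ have $C^1$ norm at most $A^{-4}$, with $A$ large. Then for every open set $E\subset H^{s-1}$,
\[
\PP\big(u_0+F(u_0)\in E\big)\le e^2\,\PP(E)+e^{-A^3}.
\]
\end{lemma}

\begin{proof}
Use the real standard Gaussian coordinates $x=(x_i)$ of $u_0$. The embedding $H^s\subset H^{s-1}$ is Hilbert--Schmidt. So in these coordinates $|F|_{\ell^2}$ and $\|DF\|_{HS}$ are at most $\eps=CA^{-4}$. Let $F_d$ consist of the first $d$ components of $F$, and condition on the other coordinates. For $|\tau|\le1/(2\eps)$ the map $x\mapsto x+\tau F_d$ is a diffeomorphism of $\R^d$. Its Jacobian relative to the Gaussian measure is
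\[
J_\tau=\det(I+\tau DF_d)\,e^{-\tau x\cdot F_d-\tau^2|F_d|^2/2}=e^{-\tau Y+O(\tau^2\eps^2)},\qquad Y=x\cdot F_d-\operatorname{div}F_d ,
\]
uniformly in $d$. Since $\mathbb EJ_\tau=1$, the choice $\tau=-1/(2\eps)$ gives $\PP(Y>1)\le Ce^{-1/(2\eps)}\le e^{-A^3}$. The choice $\tau=1$ gives $\PP(E)\ge e^{-2}\PP(x+F_d\in E,\ Y\le1)$. Let $d\to\infty$ and apply Fatou's lemma, using that $E$ is open.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-up}]
Let $h_0=A^2-1-C_L\delta A^2$, with $C_L$ from Lemma \ref{lem-large}. If $h_0\le0$, the claim is trivial after enlarging $C_L$. Otherwise put $H=h_0^2/(aA)^2$ and $N=\lceil A/\delta\rceil$. For $\bla\in\Omega^N$ write $B^+_{\bla}=\prod_jB^+_{\lambda_j}$. For allowed $v$ define
\[
\Pi(v,\bla)=\prod_{j=1}^NK(v_{j-1},\lambda_j)^2,\qquad v_N=v,\quad v_{j-1}=B^-_{\lambda_j}v_j .
\]
Integrating successively in $\lambda_1,\dots,\lambda_N$ and using Lemma \ref{lem-area}, we get
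\begin{equation}\label{moment}
\int_{\Omega^N}\Pi(v,\bla)\,d\bla\le A^{CN}.
\end{equation}

\textbf{Step 1 (A peak makes $\Pi$ large).} Let $u_0\in\cC$ and $|u(t,0)|\ge A^2-1$. Set $v_0=u(t)$, $v_j=B^+_{\lambda_j}v_{j-1}$ and $h_j=h_{j-1}-2\Im\lambda_j$. Then $|v_j(0)|\ge h_j+C_L\delta A^2$ for all $j$, and $h_N\le0$. While $h_{j-1}>0$, choose $\lambda_j$ in the set given by Lemma \ref{lem-large} for $(v_{j-1},h_{j-1})$. Afterwards choose it freely in $\Omega$. These sequences form a set of measure at least $A^{-2N}$, and for each of them
\[
\log\Pi(v_N,\bla)>\frac2{(aA)^2}\sum_{h_{j-1}>0}h_{j-1}(h_{j-1}-h_j)\ge H .
\]
Hence the probability to be estimated is at most
\begin{equation}\label{fub}
A^{2N}\int_{\Omega^N}\PP(E_{\bla})\,d\bla,\qquad E_{\bla}=\{u_0\in\cC:\ \Pi(B^+_{\bla}\Phi_tu_0,\bla)>e^H\}.
\end{equation}

\textbf{Step 2 (Freezing the parameters).} Let $\lambda,\lambda^\circ\in\Omega$ be close and let $u\in\cK_3$. By (D1),
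\[
B^-_{\lambda^\circ}B^+_\lambda u-u=4\Im\lambda\;P_{12}+4\Im\lambda^\circ\,P^\circ_{12}.
\]
Here $P$ projects onto $(1,m_+(\lambda))$, and $P^\circ$ projects onto
\[
\Big(I-P+\frac{\lambda^\circ-\lambda}{\lambda^\circ-\bar\lambda}P\Big)\binom{m_-(\lambda^\circ)}{1}.
\]
By Lemma \ref{lem-WKB} this vector is bounded away from zero. If its term containing $\lambda^\circ-\lambda$ is dropped, $P^\circ$ becomes $I-P$. So $B^-_{\lambda^\circ}B^+_\lambda-\mathrm{id}$ has $C^1$ norm at most $A^C|\lambda-\lambda^\circ|$ as a map from $\cK_3$ to $H^s$.

The set $\cK$ is closed and convex, so $\dist(\cdot,\cK)^2$ is of class $C^1$. We use it to cut this map off outside $\cK_2$ without changing it on $\cK_1$. The result satisfies the hypothesis of Lemma \ref{lem-Gauss} when $|\lambda-\lambda^\circ|\le A^{-C'}$, for a suitable $C'$.

Split $\Omega$ into $A^C$ pieces of diameter at most $A^{-C'}$. This splits $\Omega^N$ into $A^{CN}$ boxes. Fix a box $\mathcal Q$ and a point $\bla^\circ\in\mathcal Q$. For $\bla\in\mathcal Q$ let $\Theta=\prod_jB^-_{\lambda_j^\circ}B^+_{\lambda_j}$. Starting from a point of $\cC$, the factors of $\Theta$ move it by at most $CNA^{-4}<1$ in total, so the cut-offs have no effect. Also $B^+_{\bla^\circ}\Phi_t\Theta=B^+_{\bla}\Phi_t$. Thus $\Theta$ maps $E_{\bla}$ into the open set
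\[
E'_{\bla}=\{u_0\in\cC':\ \Pi(B^+_{\bla^\circ}\Phi_tu_0,\bla)>e^H\}.
\]
Applying Lemma \ref{lem-Gauss} $N$ times gives $\PP(E_{\bla})\le e^{2N}(\PP(E'_{\bla})+Ne^{-A^3})$.

In $E'_{\bla}$ the first argument of $\Pi$ does not depend on $\bla$. By Fubini's theorem, Markov's inequality and \eqref{moment},
\[
\int_{\mathcal Q}\PP(E'_{\bla})\,d\bla\le A^{CN}e^{-H}\,\PP(\cC').
\]
Summing over the boxes, we bound \eqref{fub} by $A^{CN}(e^{-H}\PP(\cC')+e^{-A^3})$. Since $N\log A=o(A^2)$ and $H\ge(a^{-2}-C_L\delta)A^2$ for a larger $C_L$, the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{prop-low}}\label{sec-low}

Let $A$ be large and admissible. For $1\le j\le n$ define $\theta_j\in(0,\pi/2)$ by $\sin\theta_j=j/2A$, and put
\[
\eta_j=A\cos\theta_j,\qquad\omega_j=2j\eta_j=2A^2\sin2\theta_j,\qquad\chi_j^\pm=(1,-e^{\mp i\theta_j}).
\]
Admissibility gives $\eta_j\ge\sqrt{A/8}$. Let $G_{jj}=0$, and for $j\ne k$ let
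\begin{equation}\label{G}
G_{jk}=\log\frac{\sin(\theta_j+\theta_k)}{|\sin(\theta_j-\theta_k)|}=\sum_{m\ge1}\frac2m\sin2m\theta_j\,\sin2m\theta_k .
\end{equation}
Then $0\le G_{jk}\le\log(\pi A/|j-k|)$.

A map between real Banach spaces, depending on $A$, is called \emph{tame} if it is defined on the ball of radius $A^{-C}$ about the origin and has $C^2$ norm at most $A^C$ there. The exponent must be absolute, and in particular independent of any indices. Tameness is preserved by sums, by products, and by composition with a tame map vanishing at the origin. It is also preserved by reciprocals, logarithms and the implicit function theorem, provided the value or derivative to be inverted has an inverse bounded by $A^C$ at the origin. We use only a bounded number of these operations. The variable $q$ is measured in $H^1$, and all exponents written $C$ in this section are absolute.

Consider $\cL=\cL_{v_q}$ with the boundary condition $\psi(2\pi)=(-1)^j\psi(0)$. It is symmetric for the bilinear form
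\[
\langle\psi,\phi\rangle=\frac1{2\pi}\int_0^{2\pi}(\psi_1\phi_2+\psi_2\phi_1)\,dx .
\]
Let $\cV_j(q)$ be its spectral subspace for the disc $|\lambda-i\eta_j|<1/(100A)$.

\begin{lemma}\label{lem-coord}
The space $\cV_j(q)$ has a basis $e_j^\pm(q)$, tame with values in $H^1(0,2\pi)$, such that $e^\pm_j(0)=e^{\pm ijx/2}\chi_j^\pm$, $\langle e_j^\pm,e_j^\pm\rangle=0$ and
\begin{equation}\label{block}
\cL e_j^+=\mu_je_j^++b_je_j^-,\qquad\cL e_j^-=a_je_j^++\mu_je_j^- .
\end{equation}
The functions $\mu_j,a_j,b_j$ are tame. The map $q\mapsto(a,b,w)$ vanishes at $0$ and has a tame inverse, which satisfies
\begin{equation}\label{psmall}
\|p\|_{H^1}\le A^C\big(|a|+|b|+\|w\|_{H^1}^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For $q=0$ the operator acts on $e^{irx}\CC^2$, $r\in j/2+\Z$, as the matrix $-r\sigma_3-iA\sigma_1$, whose square is $r^2-A^2$. If $r\ne\pm j/2$, then $|r^2-j^2/4|\ge1$. Hence the only eigenvalue in the closed disc is $i\eta_j$, with eigenfunctions $e_j^\pm(0)$. On the boundary circle the resolvent has norm at most $A^C$ from $L^2$ to $H^1$. By the Neumann series, the Riesz projection is tame.

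The vectors $e^\pm_j(0)$ are null, and their pairing is $-2\cos\theta_j$. Apply the Riesz projection to them. Then add to each image the small multiple of the other that makes it null. This defines $e_j^\pm(q)$. The diagonal coefficients in \eqref{block} agree because $\cL$ is symmetric.

We have $b_j=\langle(\cL-i\eta_j)e_j^+,e_j^+\rangle/\langle e_j^+,e_j^-\rangle$, and similarly for $a_j$. So the linear parts of $b_j$ and $a_j$ are $i/(2\cos\theta_j)$ times
\[
e^{-2i\theta_j}\hat q_{-j}+\overline{\hat q_j}\qquad\text{and}\qquad e^{2i\theta_j}\hat q_j+\overline{\hat q_{-j}} .
\]
The first expression and the conjugate of the second are linear forms in $(\hat q_{-j},\overline{\hat q_j})$. Their determinant has modulus $2\sin2\theta_j\ge A^{-C}$. The inverse function theorem applies, and \eqref{psmall} holds because the linear parts do not involve $w$.
\end{proof}

Suppose that all $a_jb_j\ne0$. Choose square roots $g_j$ of $a_jb_j$ and write
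\begin{equation}\label{logs}
g_j=e^{\gamma_j},\qquad a_j=e^{\gamma_j-\zeta_j},\qquad b_j=e^{\gamma_j+\zeta_j},\qquad\xi_j=e^{\zeta_j}.
\end{equation}
The eigenvalues $\mu_j\pm g_j$ are simple, with eigenfunctions $e_j^+\pm\xi_je_j^-$. Put $E_j=\mu_j+g_j$. It is a simple eigenvalue of every isospectral potential. Let $B_j$ be the Darboux transformation built from its eigenfunction. By (D2) and (D3), the $B_j$ are commuting involutions of the isospectral set, and they commute with $\Phi_t$.

We use three kinds of \emph{moves}:
\begin{itemize}
\item the flow $\Phi_\tau$, with $0\le\tau\le A^{-3}$ (here we put $\eps=0$);
\item a \emph{down} move, which is $B_k$ applied when $\eps:=\xi_k^{-1}$ is small;
\item an \emph{up} move, which is $B_k$ applied when $\eps:=\xi_k$ is small.
\end{itemize}
We write the image of $v_q$ as $e^{i\vartheta}v_{\tilde q}$. The moves do not change $\mu_j$ and $g_j$.

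\begin{lemma}\label{lem-moves}
For each move there are tame maps $\mathcal F$ and $\mathcal R$, vanishing at the origin, such that
\[
\tilde q=\mathcal F(q,\eps),\qquad\tilde\zeta_j=\zeta_j+d_j+\mathcal R_j(q,\eps)\pmod{2\pi i}.
\]
For the flow, $d_j=\omega_j\tau$. For the down and up moves, $d_j=\delta_{jk}\gamma_k+\kappa_{jk}$ and $d_j=-(\delta_{jk}\gamma_k+\kappa_{jk})$ respectively. The constants $\kappa_{jk}$ satisfy $\Re\kappa_{jk}=-G_{jk}$ for $j\ne k$, and $\Re\kappa_{kk}=O(\log A)$.

The derivative $D_q\mathcal F(0,0)$ preserves the space of functions with frequencies $|l|>n$. On this space it preserves the form
\[
Q(w)=\frac1{2\pi}\int\big(|w_x|^2-4A^2(\Re w)^2\big)dx,\qquad A^{-C}\|w\|_{H^1}^2\le Q(w)\le C\|w\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
We begin with a remark on \eqref{block}. Suppose that $\cT:\cV_j(q)\to\cV_j(\tilde q)$ intertwines the two operators. Let $t_+,t_-$ be its diagonal entries in the bases $e_j^\pm$. Comparing off-diagonal entries in the intertwining relation gives $t_+a_j=\tilde a_jt_-$. If $t_\pm\ne0$, this means
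\begin{equation}\label{mult}
\tilde\xi_j=(t_-/t_+)\,\xi_j .
\end{equation}

\textbf{Step 1 (The flow).} Picard iteration in $H^1$ shows that $\tilde q$ and $\vartheta$ are tame. Let $\cT$ transport the two eigenfunctions by \eqref{Lt} and multiply them by $e^{-i\vartheta\sigma_3/2}$. The transported vectors solve
\[
\phi_t=\big(-2i\sigma_3\cL^2+2U\cL+i\sigma_3(U_x-U^2)-\tfrac i2\vartheta_t\sigma_3\big)\phi .
\]
Here $\vartheta_t$ is a tame function of the current value of $q$, equal to $2A^2$ at $0$. The pairings $\langle\phi,e_j^\pm(0)\rangle$ are tame linear coordinates on $\cV_j$. They therefore solve a linear $2\times2$ system with tame coefficients, and $\cT$ is tame. At $q=0$ the operator above multiplies $e_j^\pm(0)$ by $\mp\omega_j/2$. Now use \eqref{mult}.

\textbf{Step 2 (A down move, $j\ne k$).} Drop the index $k$. The transformation is built from $\psi=e^-+\eps e^+$ at $E=\mu+b\eps$. With these expressions, \eqref{Darboux} defines a tame function of the independent variables $(q,\eps)$. We define $\vartheta$ as the argument of the mean of $\tilde u$, and $\mathcal F$ as the mean-zero part of $e^{-i\vartheta}\tilde u$. At the origin $\tilde u=-Ae^{-2i\theta}$, so $\mathcal F=0$ and $\vartheta=\pi-2\theta$.

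By (D1), the tame operator $\cT=e^{-i\vartheta\sigma_3/2}(\cL+D(0))$ is an intertwiner. At the origin $D$ does not depend on $x$, so $\cT$ is diagonal, and
\[
|t_\pm|^2=\frac{|D(i\eta_j)\chi_j^\pm|^2}2=\eta_j^2+\eta_k^2-2\eta_j\eta_k\cos(\theta_j\pm\theta_k)=A^2\sin^2(\theta_j\pm\theta_k).
\]
The claim follows from \eqref{mult}.

\textbf{Step 3 (A down move, $j=k$).} Let $\psi'=e^--\eps e^+$ be the eigenfunction for $\mu-g$. Let $\tilde\psi$ be as in (D2), and put
\[
\phi=(\cL+D(0))e^+=2i\Im E\,\det(\psi,e^+)\,\tilde\psi+b\psi' .
\]
Since $e^+=(\psi-\psi')/2\eps$ and $g=b\eps$, equation \eqref{Lx} gives $\partial_x\det(\psi,e^+)=-ib\det(\psi,\sigma_3\psi')$. Hence $\phi=W\tilde\psi+bZ$, where
\[
W=2i\Im E\,\det(\psi,e^+)|_{x=0},\qquad Z=\psi'+2\Im E\;\tilde\psi\int_0^x\det(\psi,\sigma_3\psi')\,dx'
\]
are tame. For a function $f$ put
\[
f_\pm=\frac{\langle e^{-i\vartheta\sigma_3/2}f,\,e^\mp(\tilde q)\rangle}{\langle e^+(\tilde q),e^-(\tilde q)\rangle}.
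\]
The function $\tilde\psi$ is an eigenfunction of the new potential for $\mu+g$. Since $\cL+D(0)$ annihilates $\psi$, the function $\phi$ is an eigenfunction for $\mu-g$. Thus $\tilde\psi_-=\tilde\xi\tilde\psi_+$ and $\phi_-=-\tilde\xi\phi_+$. Solving for $\tilde\xi$, we obtain
\[
\tilde\xi=-\,b\,\frac{Z_-}{2W\tilde\psi_++bZ_+},\qquad b=e^{\gamma+\zeta}.
\]
At the origin $|W|=4\eta\sin\theta$ and $|\tilde\psi_+|=1/2$. The coefficient of $e^{-ikx/2}$ in $Z$ is then
\[
\chi^-+i\cot\theta\,(1,e^{i\theta})=\frac{ie^{-i\theta}}{\sin\theta}(1,e^{3i\theta}).
\]
The matrix $e^{-i\vartheta\sigma_3/2}$ turns this into a multiple of $\chi^-$, so $|Z_-|=1/\sin\theta$. The factor multiplying $b$ is therefore tame, with modulus between $A^{-C}$ and $A^C$ at the origin. This proves the claim.

\textbf{Step 4 (An up move).} Steps 2 and 3, with $+$ and $-$ exchanged, give $d_j=-\delta_{jk}\gamma_k+\kappa'_{jk}$ for some constants $\kappa'_{jk}$. A down move followed by an up move is the identity. Letting $(q,\eps)\to0$ shows that $\kappa'_{jk}=-\kappa_{jk}$ modulo $2\pi i$.

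\textbf{Step 5 (High frequencies).} The lines spanned by $e_k^\pm$ are the two null lines of $\cV_k$. Hence $\mathcal F(\cdot,0)$ commutes with translations, for every move. Its derivative at $0$ then preserves each space spanned by $e^{\pm ilx}$.

The surface $\{a=b=0\}$ is tangent at $0$ to the high frequencies, by \eqref{psmall}. On it $e_k^\pm$ are eigenfunctions, so $\mathcal F(\cdot,0)$ comes from the flow or from a true Darboux transformation. Thus it preserves the mass and energy of $v_q$, first for smooth $q$ and then by continuity. The quadratic part of this energy is $2\pi Q(q)$, which gives the invariance of $Q$. The lower bound on $Q$ follows from $n+1-2A\ge1/4$.
\end{proof}

To leading order the moves translate the vector $y=\Re\zeta$. By \eqref{logs}, the potential stays near the plane wave as long as each $|y_j|$ is well below $-\Re\gamma_j$. The next lemma arranges this with $\sum_j|\Re\gamma_j|=o(A^2)$. Let $J$ be the set of integers in $[A^{0.3},2A-A^{0.3}]$.

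\begin{lemma}\label{lem-schedule}
Let $T>0$ and $O\subset J$. There are numbers $\Lambda_j\ge A^{0.59}$ with $\sum_j\Lambda_j=O(A^{1.95})$, and integers $n_j$, with the following properties. The integer $n_j$ is odd exactly when $j\in O$, and $n_j\ne0$ for $j\in J$. Let $S=\operatorname{diag}(\Lambda_j)+G$, with columns $S_k$. There is a path in $\R^n$, starting at $0$, made of at most $A^7$ steps
\[
y\mapsto y+\tau\omega\quad(0\le\tau\le A^{-3}),\qquad y\mapsto y-\sgn(y_k)S_k\quad(\text{with }|y_k|\ge\Lambda_k/2),
\]
such that:
\begin{itemize}
\item[(1)] the times $\tau$ add up to $T$, and the signs $\sgn(y_k)$ of the steps with index $k$ add up to $n_k$;
\item[(2)] $|y_j|\le0.51\Lambda_j$ for all $j$ along the path, and $y_j=0$ at its end for $j\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1 (Choice of $n_j$ and $\Lambda_j$).} As a function of a real variable $k$, $G_{jk}$ is monotone on each side of $j$. Comparison with an integral and \eqref{G} give
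\[
\sum_kkG_{jk}=2A^2\int_0^{\pi/2}\log\frac{\sin(\theta_j+\theta)}{|\sin(\theta_j-\theta)|}\,\sin2\theta\,d\theta+O(A\log A)=\frac\pi2\omega_j+O(A\log A).
\]
For $j\in J$ let $n_j$ be an integer of the required parity within distance $1$ of $\frac{2T}\pi(1-A^{-0.05})j$. Let $n_j=0$ for $j\notin J$. Define
\[
\Lambda_j=\frac1{n_j}\Big(T\omega_j-\sum_kG_{jk}n_k\Big)\quad(j\in J),\qquad\Lambda_j=4T\omega_j+A^{1.1}\quad(j\notin J).
\]
There are $O(A^{0.3})$ indices outside $J$, and $G_{jk}\ge0$. So for $j\in J$,
\[
-O(A\log A)\le n_j\Lambda_j-A^{-0.05}T\omega_j\le O(A^{1.3}\log A).
\]
On $J$ we have $\omega_j\ge A^{1.3}$ and $\eta_j\ge A^{0.65}/2$. Off $J$ we have $\omega_j=O(A^{1.65})$. The stated bounds on $\Lambda_j$ follow. Write $\mathbf n=(n_j)$. The vector $r=T\omega-S\mathbf n$ vanishes on $J$ and satisfies $|r_j|\le\Lambda_j/4$ elsewhere.

We also note that
\begin{equation}\label{psd}
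f\cdot Gf\ge-C\log A\;|f|_2^2,\qquad f\in\R^n.
\end{equation}
Indeed, insert the factor $(1-A^{-3})^m$ in the series \eqref{G}. The resulting matrix is positive semidefinite. Its diagonal entries are $O(\log A)$, and its other entries differ from $G_{jk}$ by $O(A^{-2})$.

\textbf{Step 2 (Balancing).} Let $\ell=A^{0.55}$ and
\[
\Psi(y)=\sum_j\Psi_j,\qquad\Psi_j=2e^{-\Lambda_j/2\ell}\cosh(y_j/\ell).
\]
If $\Psi\le2A^3$, then $|y_j|\le0.51\Lambda_j$ for all $j$. We claim that if $A^3<\Psi\le2A^3$, some step of the second kind decreases $\Psi$ by at least $2$.

Put $f_k=\sgn(y_k)\Psi_k$ if $\Psi_k\ge4$, and $f_k=0$ otherwise. Then $|f|_1\ge\Psi/2$, and $\ell\,\partial_j\Psi=f_j+O(1)$. If $f_k\ne0$, then $|y_k|\ge\Lambda_k/2+\ell\log2$. So the step with index $k$ is permitted, and it reduces $\Psi_k$ to at most $1$. By Taylor's formula for the other terms, the change $\delta_k\Psi$ satisfies
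\[
\delta_k\Psi\le-\frac34|f_k|-\frac{\sgn(y_k)(Gf)_k}\ell+\frac{CA\log A}\ell+\frac{C\log^2A}{\ell^2}|f|_1 .
\]
Multiply by $|f_k|$ and sum over $k$. The second term contributes $o(|f|_2^2)$ or less, by \eqref{psd}. So do the last two terms, because $|f|_1^2\le n|f|_2^2$, $|f|_1\ge A^3/2$ and $\ell^2=A^{1.1}$. Thus $\sum_k|f_k|\delta_k\Psi\le-\frac12|f|_2^2$, and $\delta_k\Psi\le-|f_k|/2\le-2$ for some $k$.

Divide $[0,T]$ into $\lceil TA^3\rceil$ equal time steps. Each of them at most doubles $\Psi$. After each one, apply the claim until $\Psi\le A^3$. This takes at most $A^7$ steps in total.

\textbf{Step 3 (The end point).} The path ends at $y=r+Sm$, where $m\in\Z^n$ is $\mathbf n$ minus the vector of signed step counts. By \eqref{psd},
\[
\sum_j(\Lambda_j-C\log A)m_j^2\le m\cdot Sm=m\cdot(y-r)\le0.76\sum_j\Lambda_j|m_j| .
\]
Since $m$ has integer entries, $m=0$. This proves (1) and (2).
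\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-low}]
Let $O=\{j\in J:\lfloor\varrho j\rfloor>\lfloor\varrho(j-1)\rfloor\}$, a set of density $\varrho$. Then
\begin{equation}\label{sums}
2\sum_{j\in O}\eta_j=(\pi\varrho+o(1))A^2,\qquad
\sum_{\substack{j,k\in O\\ j\ne k}}\log\frac{\eta_j+\eta_k}{|\eta_j-\eta_k|}=(\pi^2\varrho^2+o(1))A^2 .
\end{equation}
Both are Riemann sums for the measure $2\varrho A\cos\theta\,d\theta$ on $(0,\pi/2)$. The terms of the second sum are at most $2\log(4A/|j-k|)$, so the singularity is harmless. Its limit is computed from
\[
\log\frac{\cos\theta+\cos\theta'}{|\cos\theta-\cos\theta'|}=\sum_{m\text{ odd}}\frac4m\cos m\theta\,\cos m\theta' .
\]

\textbf{Step 1 (The auxiliary orbit).} Take the path of Lemma \ref{lem-schedule}. Replace its steps by flow moves, by down moves when $y_k>0$, and by up moves when $y_k<0$. Choose $\gamma^\circ$ with $\Re(\gamma_j^\circ+\kappa_{jj})=-\Lambda_j$. The \emph{model orbit} starts at $\zeta=0$ and has the increments $d_j$ of Lemma \ref{lem-moves}, with $\gamma=\gamma^\circ$. Its real part is the path. For $j\in J$ we have $n_j\ne0$, so we can choose $\Im\gamma_j^\circ$ so that the model orbit ends at
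\[
X_j^*=i(\pi-\theta_j).
\]
The point of this choice is that $\chi_j^++e^{X_j^*}\chi_j^-$ is parallel to $(1,1)$.

Let $\beta=A^{-C_1}$, where $C_1$ is a large absolute constant. Consider initial data whose coordinates satisfy
\begin{equation}\label{box}
|\gamma-\gamma^\circ|_\infty\le A^{-9},\qquad|\zeta|_\infty\le1,\qquad Q(w)^{1/2}\le\beta/2 .
\end{equation}
The last condition holds for the given $w$ if $C_0>C_1$. Fix $\gamma$ and give $(\zeta,w)$ the norm $\max(|\zeta|_\infty,Q(w)^{1/2}/\beta)$.

Suppose that, before some move, $\zeta$ is within distance $2$ of the model orbit and $Q(w)^{1/2}\le\beta$. By \eqref{logs} and Lemma \ref{lem-schedule}, all $|a_j|$, $|b_j|$ and $|\eps|$ are then at most $e^{-\sqrt A}$. The same bound holds for their derivatives in $\zeta$. By Lemmas \ref{lem-coord} and \ref{lem-moves}, the move is the isometry
\[
(\zeta,w)\mapsto\big(\zeta+d,\ D_q\mathcal F(0,0)w\big)
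\]
plus a remainder of $C^1$ norm at most $A^C\beta$. Here we use that the $w$-component of the remainder is quadratic in $w$ when $a=b=0$ and $\eps=0$. There are at most $A^7$ moves. If $C_1$ is large, induction shows that the supposition holds before every move. It also shows that the composition of all the moves differs from the composition of the isometries by at most $A^C\beta$ in $C^1$.

Let $v$ be the final potential, normalized to have positive mean. Then $\|v-A\|_\infty\le1$. For $j\in O$ write the line of its eigenfunction for $E_j$, at $x=0$, as $\chi_j^++e^{X_j}\chi_j^-$. In terms of the initial value of $\zeta$,
\begin{equation}\label{X}
X_j=X_j^*+\zeta_j+r_j(\zeta),\qquad\|r\|_{C^1}\le1/A .
\end{equation}
Moreover, $|E_j-i\eta_j|\le A^{-3}$ and $|\partial_\zeta E_j|\le A^Ce^{-\sqrt A}$.

\textbf{Step 2 (The true solution).} The $B_j$ are involutions that commute with each other and with the flow. Exactly those with $j\in O$ were used an odd number of times. Hence, up to a constant phase,
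\[
\Phi_Tv_q=\Big(\prod_{j\in O}B_j\Big)v .
\]
Apply these transformations in increasing order of $j$. Let $f_j\in\CC\mathbb P^1$ be the line, at $x=0$, of the eigenfunction used for $B_j$. Suppose that every $f_j$ lies in the cap of radius $A^{-3}$ about the line of $(1,1)$. Then each transformation has $P_{12}(0)=\frac12+O(A^{-3})$. By \eqref{Darboux} and \eqref{sums},
\begin{equation}\label{peak}
|(\Phi_Tv_q)(0)|\ge2\sum_{j\in O}\eta_j-O(A)\ge(\pi\varrho-\delta)A^2 .
\end{equation}

\textbf{Step 3 (The volume).} By (D1), the line with coordinate $X_j$ is obtained from $f_j$ by applying the matrices
\[
P_{f_k}+\alpha_{jk}(I-P_{f_k}),\qquad\alpha_{jk}=\frac{E_j-E_k}{E_j-\bar E_k},
\]
for $k\in O$, $k<j$, in decreasing order of $k$. Here $P_{f_k}$ is the orthogonal projection onto $f_k$. Write the result as $X=\mathcal X(f,E)$.

Each of these matrices fixes $f_k$ and multiplies the slope relative to $f_k$ by $\alpha_{jk}$, where $|\alpha_{jk}|<1$. Hence all intermediate lines stay within $O(A^{-2})$ of $(1,1)$. There each map has spherical derivative between $|\alpha_{jk}|$ and $1+O(A^{-4})$. Passing from a line to its coordinate $X_j$ distorts distances by a factor $O(A)$. It follows that
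\[
|\mathcal X-X^*|_\infty=O(1/A),\qquad|\partial_E\mathcal X|\le A^C .
\]
Since $\mathcal X_j$ depends only on the $f_k$ with $k\le j$, the real Jacobian of $\mathcal X$ in $f$ is at least
\begin{equation}\label{jac}
A^{-Cn}\prod_{k<j}|\alpha_{jk}|^2=\exp\big(-(\pi^2\varrho^2+o(1))A^2\big).
\end{equation}
The equality follows from \eqref{sums} and $|\eta_j-\eta_k|\ge1/(8A)$.

Fix $\gamma$, $w$ and the $\zeta_j$ with $j\notin O$, subject to \eqref{box}. For every $f$ in the product of the caps, consider the equations
\[
\zeta_j=\mathcal X_j(f,E(\zeta))-X_j^*-r_j(\zeta),\qquad j\in O .
\]
On the unit polydisc the right side has $C^1$ norm $O(1/A)$. So there is a unique solution $\zeta_O(f)$, and by \eqref{X} the corresponding datum satisfies \eqref{peak}. The map $f\mapsto\zeta_O(f)$ is injective, because the datum determines $f$. By the implicit function theorem its Jacobian is at least $2^{-2n}$ times \eqref{jac}.

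The caps, and the ranges of $\gamma$ and of the other $\zeta_j$, have total volume at least $A^{-Cn}$. The map $(\gamma,\zeta)\mapsto(a,b)$ is injective on \eqref{box}, with Jacobian
\[
\prod_j4|a_jb_j|^2\ge A^{-Cn}e^{-4\sum_j\Lambda_j}=e^{-o(A^2)} .
\]
Finally, for fixed $w$ the map $p\mapsto(a,b)$ has Lipschitz constant at most $A^C$. Therefore the vectors $p$ that we have constructed fill a set of measure at least $\exp(-(\pi^2\varrho^2+o(1))A^2)$. They satisfy \eqref{peak}, and \eqref{psmall} gives the required bound on $\|p\|_{H^1}$ if $C_0$ is large. This completes the proof.
\end{proof}

\end{document}
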